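\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ivol}{Ivol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\bir}{\dashrightarrow}
\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exa}[subsection]{Example}

\title{Stable pairs with coefficients in an ordered field}
\author{Claude}
\date{Autonomous unpublished manuscript}

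\begin{document}

\begin{abstract}
We prove that stable pairs of fixed dimension and volume, with coefficients in a DCC subset of an arbitrary ordered field, form a bounded family, and that the possible volumes satisfy the DCC. We deduce the existence of projective coarse moduli spaces. The case of the field $\R(t)$ extends Birkar's theorems on stable minimal models to real coefficients, to polarisations with negative coefficients or with several scales, and to non-reduced bases.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

The ground field $k$ is algebraically closed of characteristic zero. The ordered fields below serve only as fields of coefficients for divisors.

Hacon, M\textsuperscript{c}Kernan and Xu proved that stable pairs of given dimension and volume, with rational coefficients in a DCC set, form a bounded family \cite{HMX18}. Birkar \cite{B22} carried this over to all non-negative Kodaira dimensions. His \emph{stable minimal models} $(X,B),A$ are slc pairs with $K_X+B$ semi-ample, together with a divisor $A\ge0$ such that $(X,B+tA)$ is stable for small $t>0$. By \cite[Theorem 1.12]{B22} they are bounded once one fixes the dimension $d$, a DCC set of rational coefficients, the polynomial
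$$\sigma(t)=(K_X+B+tA)^d,$$
and finitely many values for the volume of $A$ on the general fibres of the contraction defined by $K_X+B$. This leads to projective moduli spaces for families over reduced bases \cite[Theorem 1.14]{B22}.

Birkar conjectured that the condition on the fibres is superfluous. Hu, Liu and Shen have recently confirmed this, for rational coefficients and effective $A$, by combining his argument with the DCC for Iitaka volumes \cite[Corollary 1.3]{HLS26}. For klt pairs with bounded fibre volume there are also results allowing real coefficients \cite{Z23} or polarisations by divisor classes \cite{J23}.

If $t$ is regarded as an infinitesimal, then $(X,B+tA)$ is a stable pair with coefficients in $\R(t)$, and $\sigma$ is its volume. We show that the theorem of Hacon, M\textsuperscript{c}Kernan and Xu holds over every ordered field, with no additional hypothesis.

\vspace{0.4cm}
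{\textbf{\sffamily{Stable pairs over an ordered field.}}}
Let $\F$ be an ordered field.

\begin{defn}\label{d-stable}
A \emph{stable $\F$-pair} $(X,\Delta)$ consists of a connected projective scheme $X$ and a divisor with coefficients in $\F$ which can be written as a finite sum $\Delta=\sum\lambda_j\Delta^j$, where
\begin{itemize}
\item the $\lambda_j\in\F$ are positive and $\sum\lambda_j=1$,
\item each $\Delta^j$ is a $\Q$-divisor, $(X,\Delta^j)$ is slc and $K_X+\Delta^j$ is nef, and
\item $\sum(K_X+\Delta^j)$ is ample.
\end{itemize}
Its \emph{volume} is $(K_X+\Delta)^{\dim X}\in\F$.
\end{defn}

\begin{exa}
For $\F=\R$ these are the usual stable pairs. Order $\R(t)$ by the values of functions at small $t>0$. Then $(X,\Delta)$ is a stable $\R(t)$-pair exactly when $(X,\Delta(t))$ is stable for all small $t>0$; see \ref{ss-frames}. Stable minimal models correspond to $\Delta=B+tA$ with $A\ge0$.
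\end{exa}

\begin{exa}
Let $B$ be a triangle in $\PP^2$ and $C$ a general quartic through its vertices. Then $(\PP^2,(1-t)B+tC)$ is stable of volume $t^2$. The polarisation $C-B$ is not effective, and its support contains every lc centre of $(\PP^2,B)$.
\end{exa}

\begin{exa}
Boundaries $B+t_1A_1+\dots+t_rA_r$ with $1\gg t_1\gg\dots\gg t_r>0$ describe towers of fibrations in which each stage has its own polarisation. Boundaries with two such scales occur for fibred surfaces in \cite{ISZ25}.
\end{exa}

\vspace{0.4cm}
{\textbf{\sffamily{Boundedness.}}}
The following is our main result.

\begin{thm}\label{t-bnd}
Let $\F$ be an ordered field, $d\in\N$, and $\Phi\subset\F$ a DCC set. Consider the stable $\F$-pairs of dimension $d$ with coefficients in $\Phi$.
\begin{enumerate}
\item Their volumes form a DCC subset of $\F$.
\item Those of a given volume $\sigma\in\F$ form a bounded family. More precisely, their coefficients lie in a finite set, and the decompositions in Definition \ref{d-stable} can be chosen so that the $\lambda_j$ are fixed, the intersection numbers of the $K_X+\Delta^j$ lie in a finite set, and a fixed multiple of $\sum(K_X+\Delta^j)$ is very ample.
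\end{enumerate}
\end{thm}

The set $\Phi$ may involve infinitely many scales. For $\F=\R(t)$, the fixed $\lambda_j$ are positive on a fixed interval, so we obtain the following.

\begin{cor}\label{c-smm}
Let $d\in\N$ and let $\Phi\subset\R(t)$ be a DCC set. Consider the $d$-dimensional pairs $(X,\Delta(t))$ with coefficients in $\Phi$ which are stable for all small $t>0$. Their volume functions satisfy the DCC. Those with a given volume function form a bounded family and are stable on a common interval $0<t\le\tau$.

In particular, slc stable minimal models with fixed $d$, fixed $\sigma\in\R[t]$, and coefficients in a DCC set of real numbers are bounded.
\end{cor}

Upper bounds on the coefficients of $\sigma$ would not be enough; see Section \ref{s-example}.

\vspace{0.4cm}
{\textbf{\sffamily{Moduli.}}}
For a real vector $b=(b_1,\dots,b_p)$, Koll\'ar defines stable families $(X,\sum b_iD_i)\to S$ over arbitrary $k$-schemes \cite[Chapter 8]{K23}. Besides stability of the fibres, he requires that $X$ be flat, that the $D_i$ be K-flat, and that certain reflexive sheaves built from $\omega_{X/S}$ and the $D_i$ be flat and compatible with base change. Which sheaves occur depends only on the rational affine relations among the $b_i$. So the same definition applies when $b_i\in\F$, $0<b_i\le1$. Let $\mathcal M(b,d,\sigma)$ be the resulting stack of families whose geometric fibres are stable $\F$-pairs of dimension $d$ and volume $\sigma$.

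\begin{thm}\label{t-moduli}
$\mathcal M(b,d,\sigma)$ is a proper Deligne--Mumford stack with a projective coarse moduli space.
\end{thm}

Birkar's families correspond to $b=(c,ct)$. The theorem gives the extensions to non-reduced bases, real coefficients and marked divisors proposed in \cite[Section 11]{B22}.

\vspace{0.4cm}
{\textbf{\sffamily{Global ACC.}}}
Along the way we extend \cite[Theorem 1.5]{HMX14}.

\begin{thm}\label{t-acc}
Let $\F,d,\Phi$ be as in Theorem \ref{t-bnd}. The projective lc $\F$-pairs $(X,\Delta)$ of dimension at most $d$ with coefficients in $\Phi$ and $K_X+\Delta\equiv0$ have their coefficients in a finite subset of $\Phi$.
\end{thm}

\vspace{0.4cm}
{\textbf{\sffamily{Method and sources.}}}
We expand the coefficients as Hahn series. The truncations of $K_X+\Delta$ define a tower of contractions. For a sequence of pairs we isolate the largest bounded part of the tower. We then show that, unless this is all of $X$, the first intersection numbers which vary must increase.

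We rely on three recent results that are available as preprints: log abundance \cite{OAI26a}, a lower bound for Iitaka volumes with rational coefficients \cite{OAI26b,HLS26}, and b-semi-ampleness \cite{BFMT25}. They are stated in \ref{ss-mmp}, \ref{ss-vol} and Section \ref{s-adj}.

Several ideas are borrowed. Cutting by divisors from the base and then applying the cone theorem is Birkar's method \cite{B22}. The toroidal reduction in Section \ref{s-bir} and the use of adjunction in Section \ref{s-acc} follow \cite{HMX13,HMX14,HMX18}. The argument with triples in Proposition \ref{p-bir} comes from the theory of better-quasi-orders \cite{NW65}. Lemma \ref{l-ivol} is in the spirit of the uniform rational polytopes of \cite{CHL22}. Section \ref{s-moduli} is modelled on \cite{KX20,B22}, and moduli of Calabi--Yau pairs were used to control adjunction in \cite{BH22}.

\section{\bf Preliminaries}

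By the Lefschetz principle we may take $k=\C$; the bounds we obtain then hold over every $k$. Terminology is as in \cite[Section 2]{B22}. In particular $a(E,X,B)$ is the log discrepancy, and lc pairs are normal and irreducible.

\subsection{DCC sets and sequences}\label{ss-dcc}
Finite unions and sums of DCC subsets of $\F$ are DCC. \emph{Neumann's lemma} \cite{Ne49} says that the finite sums of elements of a DCC set of positive elements form a DCC set, and that each of them is such a sum in only finitely many ways. So if $\Phi\subset[0,1]$ is DCC, then so is
$$D(\Phi)=\{1-(1-\psi)/m\mid m\in\N,\ \psi\le1\text{ a finite sum of elements of }\Phi\}.$$

Most proofs concern sequences of pairs indexed by $n\in\N$. We often omit the index and pass to subsequences freely. The words \emph{constant}, \emph{bounded} and \emph{increasing} refer to the dependence on $n$.

\subsection{Frames}\label{ss-frames}
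A \emph{frame} is a finite sequence of positive elements $\lambda_j\in\F$, linearly independent over $\Q$, with sum $1$.

Any $a_1,\dots,a_p\in[0,1]$ are non-negative rational combinations of a frame lying in the $\Q$-span of $1,a_1,\dots,a_p$. Indeed, intersect the unit cube with the smallest rational affine subspace containing $a=(a_i)$, and triangulate the result by rational simplices. These also cover its $\F$-points. Take the barycentric coordinates of $a$ in the simplex whose relative interior contains it. They are independent by minimality of the subspace. In particular any two frames have a common \emph{refinement}, that is, a frame of which all their elements are non-negative rational combinations.

Let $\Delta$ be a divisor with coefficients in $[0,1]\subset\F$. For a suitable frame we can write $\Delta=\sum\lambda_j\Delta^j$ with unique $\Q$-divisors $\Delta^j$, the \emph{vertices}. The $\R$-divisors
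$$\Delta_q=\sum q_j\Delta^j,\qquad q_j>0,\quad\sum q_j=1,$$
are the \emph{approximations} of $\Delta$. After a refinement, the new vertices are convex combinations of the old ones, and the new approximations are among the old ones. We say that $(X,\Delta)$ is lc, that $K_X+\Delta$ is nef, and so on, if this holds for all the approximations in some frame.

Given finitely many rational affine functions $\ell$ of the coefficients, there is a frame in which every $\ell(\Delta_q)$ has the sign of $\ell(\Delta)$. Call a condition \emph{polyhedral} if it defines a rational polytope of boundaries with a given support. Such a condition holds for $\Delta$ exactly when its inequalities hold in $\F$, and it then holds for the vertices in a suitable frame. Being slc is polyhedral. So is being slc with nef log canonical divisor \cite[Theorem 4.7.2]{F17}. Hence Definition \ref{d-stable} says exactly that $(X,\Delta)$ is slc and $K_X+\Delta$ is ample.

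If the vertices are lc, a divisor with log discrepancy zero for one approximation has log discrepancy zero for $\Delta$. So a $\Q$-factorial dlt model of an approximation is crepant for $\Delta$. A \emph{log smooth model} $(W,\Theta)$ of $(X,\Delta)$ is a log resolution, with $\Theta$ the birational transform of $\Delta$ plus the reduced exceptional divisor.

\subsection{Uniform sets}\label{ss-uniform}
A set of stable $\F$-pairs of dimension $d$ is \emph{uniform} if its coefficients lie in a finite set and there is one frame for which all $(X,\Delta^j)$ are slc, all $K_X+\Delta^j$ are nef, and their intersection numbers lie in a finite set. By \ref{ss-frames}, the frame can be taken in the $\Q$-span of $1$ and the coefficients.

For a uniform set and a fixed rational $q$, the pairs $(X,\Delta_q)$ are bounded and a fixed multiple of $K_X+\Delta_q$ is very ample \cite[Theorem 1.1]{HMX18}. So Theorem \ref{t-bnd}(2) is a uniformity statement. Also, the $K_X+\Delta^j$ have bounded Cartier index, being fixed affine combinations of such divisors. Thus the log discrepancies of the lc members lie in a DCC set $\frac1m\sum\Z^{\ge0}\lambda_j$.

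A finite union of uniform sets is uniform. If every sequence in a set has a uniform subsequence, then the set is uniform. Indeed, it has finitely many coefficients, so there are only countably many choices of a frame and a finite set of intersection numbers. If the set were not uniform, we could pick its $n$-th member so that none of the first $n$ choices works for it.

\subsection{Minimal models}\label{ss-mmp}
By \cite{OAI26a}, a nef log canonical divisor on a projective lc pair with rational boundary is semi-ample, and a smooth projective variety with pseudo-effective canonical divisor has non-negative Kodaira dimension. (See \cite[Section 1]{HLS26} for a related proof by Hu, Ji and Liu.) With \cite{H18}, this gives good minimal models for pseudo-effective projective lc pairs with real coefficients. The relative version follows by compactifying and adding the pullback of a sufficiently ample divisor.

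We use the standard consequence known as finiteness of models; see \cite[Theorem 3.4]{SC11} and the proof of \cite[Lemma 7.1]{BCHM10}. Let $(W,\Sigma)$ be log smooth and projective over $T$. Then there are finitely many birational contractions of $W$ over $T$ such that every boundary $\Theta$ supported on $\Sigma$, with $K_W+\Theta$ pseudo-effective over $T$, has one of them as a log minimal model. For each of them, being a log minimal model is expressed by finitely many strict or weak rational inequalities. Hence pseudo-effectivity is polyhedral, and log minimal models exist for $\F$-boundaries too.

If $(X,\Delta)$ is lc and $K_X+\Delta$ is nef, then the $K_X+\Delta^j$ are semi-ample in a suitable frame. So all approximations define the same contraction, the \emph{ample model}. In particular a projective log smooth $\F$-pair with big log canonical divisor has an lc model, which is stable.

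\subsection{Volumes and Iitaka volumes}\label{ss-vol}
Projective log smooth pairs $(W,C)$ of dimension $d$, with coefficients in a DCC set of real numbers and $0<\vol(K_W+C)\le c$, are log birationally bounded; see \cite[Theorem 1.3]{HMX14} and \cite[Theorem 3.1]{HMX13}. The bounded log smooth model is obtained from the image of the map given by a fixed multiple of $K_W+C$, by resolving a universal family over a stratified Hilbert scheme. It is therefore defined over any field of definition of $(W,C)$.

The Iitaka volume $\Ivol$ is the volume of the induced divisor on the ample model, and is $1$ if that model is a point. For pseudo-effective projective lc pairs of dimension $d$ with coefficients in a fixed finite set of rational numbers, it is bounded away from zero \cite[Corollary 1.2]{HLS26}; see also \cite{OAI26b}.

Write $D\preceq D'$ if $D'-D$ is pseudo-effective. This relation passes to the positive parts of Nakayama--Zariski decompositions. Suppose $M\preceq M'\preceq cM$ for semi-ample $\R$-divisors $M,M'$. Their contractions then have the same general fibres, say of dimension $f$. Comparing $M^{d-f}\cdot H^f$ and $M'^{\,d-f}\cdot H^f$ for $H$ ample gives $\Ivol(M)\le\Ivol(M')$.

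For birational lc stable $\F$-pairs, write $(Y,\Delta_Y)\le(X,\Delta)$ if the pullbacks of their log canonical divisors to a common resolution satisfy this inequality.

\begin{lem}\label{l-strict}
If $(Y,\Delta_Y)\le(X,\Delta)$, then either the birational map is an isomorphism of pairs or $\vol(K_Y+\Delta_Y)<\vol(K_X+\Delta)$.
\end{lem}
\begin{proof}
If the pullbacks agree, both varieties are their ample model. Otherwise, in a suitable frame, the pullbacks for each approximation are nef and big and differ by a non-zero effective divisor. By \cite[Theorem A]{FKL16}, subtracting such a divisor from a nef and big divisor lowers the volume. So the difference of the volumes is a rational polynomial in $q$ which is positive on the open simplex. By Tarski's transfer principle it is positive at $(\lambda_j)$.
\end{proof}

\subsection{Hahn series and truncations}\label{ss-hahn}
A sequence of pairs involves only a countable subfield of $\F$. By Hahn's embedding theorem \cite{PC83}, when dealing with sequences we may assume that $\F=\R((t^\Lambda))$ for a countable ordered abelian group $\Lambda$. Its elements are series $\sum c_\gamma t^\gamma$ with well-ordered support. The \emph{order} of a non-zero series is its least exponent, and its sign is that of the corresponding coefficient. The orders of the elements of a DCC set of positive series satisfy the ACC.

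A \emph{truncation} keeps the terms whose exponents lie in a given initial segment of $\Lambda$ containing $0$. Examples are $b_{\le\gamma}$ and $b_{<\gamma}$. Truncations are linear, fix $1$ and preserve $\le$. So they preserve DCC sets and polyhedral conditions.

For a non-zero $\F$-divisor $R=\sum t^\gamma R_\gamma$, the least $\rho$ with $R_\rho\ne0$ is its \emph{order}, and the $\R$-divisor $R_\rho$ is its \emph{leading part}. For a projective lc pair with $K_X+\Delta$ nef we write
$$K_X+\Delta=\sum_{\gamma\ge0}t^\gamma L_\gamma,$$
and let $Z_\gamma$ and $Z_{<\gamma}$ be the ample models of $K_X+\Delta_{\le\gamma}$ and $K_X+\Delta_{<\gamma}$; here $Z_{<0}$ is a point. In a frame with nef vertices, $Z_\gamma$ is defined by the sum of the $K_X+\Delta^j$ with $\ord\lambda_j\le\gamma$. So $L_\delta$ descends to $Z_\gamma$ for $\delta\le\gamma$, and $L_\gamma$ is ample on $Z_\gamma$ over $Z_{<\gamma}$.

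\begin{lem}\label{l-sign}
Consider a sequence of non-zero $\F$-divisors with coefficients in a DCC set. If their orders strictly increase, their leading parts are eventually $\le0$. If their orders strictly decrease, their leading parts are eventually $\ge0$.
\end{lem}
\begin{proof}
Positive series of strictly increasing order form a strictly decreasing sequence. So do negative series of strictly decreasing order.
\end{proof}

\section{\bf ACC over an ordered field}\label{s-acc}

In this section we prove Theorem \ref{t-acc} and some uniform statements about real approximations. We begin with finitely many scales.

\subsection{Finitely many scales}
Let $1=\epsilon_0,\epsilon_1,\dots,\epsilon_r$ be positive series of strictly increasing order, and $\V_r$ their real span. Any finite subset of $[0,1]$ lies in such a space. For $b=\sum b_i\epsilon_i$ and $x=(x_0,\dots,x_r)\in\R^{r+1}$ put
$$b^{(j)}=\sum_{i\le j}b_i\epsilon_i,\qquad b[x]=\sum b_ix_i,\qquad U_\eta=\{x\mid x_0=1,\ 0<x_{i}<\eta x_{i-1}\text{ for }i\ge1\}.$$
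The maps $b\mapsto b^{(j)}$ preserve DCC sets and polyhedral conditions. For $r\ge1$, call $\Phi\subset\V_r\cap[0,1]$ \emph{tame} if $\Phi^{(r-2)}$ is finite, $\Phi^{(r-1)}$ is DCC, and the coordinates $b_r$ are bounded from below. For $r=0$ every subset is tame. If $\Phi$ is tame and $\eta$ is small, then $b[x]>0$ for all non-zero $b\in\Phi$ and all $x\in U_\eta$.

\begin{prop}\label{p-finite}
Let $d\in\N$ and $\Phi\subset\V_r\cap[0,1]$. Assume that $\Phi$ is tame in (1) and (2), and DCC in (3). There is $\eta>0$ such that the following hold for all $x\in U_\eta$, all projective varieties of dimension $\le d$, and all boundaries with coefficients in $\Phi$.
\begin{enumerate}
\item If $X$ is $\Q$-factorial and $(X,\Delta[x])$ is lc, then $(X,\Delta)$ is lc. If moreover $X\to T$ is a Mori fibre space for $K_X+\Delta[x]$ and $C$ is a contracted curve, then $(K_X+\Delta)\cdot C<0$.
\item If $(W,\Theta)$ is log smooth and $K_W+\Theta$ is pseudo-effective, then so is $K_W+\min(1,\Theta[x])$, the minimum being taken coefficientwise.
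\item If $(X,\Delta)$ is lc and $K_X+\Delta\equiv0$, then $(X,\Delta[x])$ is lc, and the coefficients of $\Delta$ lie in a finite set depending only on $d,\Phi$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} For $r=0$, (1) and (2) are trivial and (3) is \cite[Theorem 1.5]{HMX14}. Assume the proposition for $r-1$. Suppose that (1) fails for a sequence with $x\in U_{\eta_n}$ and $\eta_n\to0$. Put
$$\Delta'=\Delta^{(r-1)},\qquad\Sigma=\Supp\Delta',\qquad\Delta'(s)=\Delta'-s\epsilon_{r-1}\Sigma\quad(s\in\R).$$
For $s$ in a fixed small interval $[0,s_0]$, the coefficients of the $\Delta'(s)$ are positive and form a tame subset of $\V_{r-1}$. Let $-c<0$ be a lower bound for the $b_r$, and let $s_n=c\eta_n$. For large $n$ we have $0\le\Delta'(s_n)[x]\le\Delta[x]$. By induction $(X,\Delta'(s_n))$ is lc, and $(K_X+\Delta'(s_n))\cdot C<0$ in the Mori fibre space case.

An element $p\in\V_r$ with $p^{(r-1)}\ge0$ is either positive or has the sign of $p[x]$. So we get a contradiction if we show, for large $n$, that $(X,\Delta')$ is lc and that $(K_X+\Delta')\cdot C\le0$ in the Mori fibre space case.

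\emph{Step 2.} Suppose $(X,\Delta')$ is not lc along a subsequence. There is a least $s\in(0,s_n]$ with $(X,\Delta'(s))$ lc, and $\Sigma$ contains an lc centre of this pair. We may assume that $s$ strictly decreases. Then $1$ and the coefficients of the $\Delta'(s)$ form a DCC set $\Psi$.

Let $\pi\colon Y\to X$ be a $\Q$-factorial dlt model, and write $\pi^*\Sigma=\Sigma_Y+G$ with $\Sigma_Y$ the birational transform. The components of $\Sigma_Y$ have coefficient less than one, so they contain no lc centre. Hence $G\ne0$. By the negativity lemma \cite[Lemma 3.6.2]{BCHM10}, some component $S$ of $G$ is covered by $\pi$-contracted curves on which $G$ is negative, and so $\Sigma_Y$ is positive.

Adjunction to a general fibre of the Stein factorisation of $S\to\pi(S)$ gives a numerically trivial lc pair with coefficients in $D(\Psi)$. One of them is $a=1-(1-\psi)/m$, where $\psi$ is a sum of elements of $\Psi$ with a summand $b-s\epsilon_{r-1}$, $b\in\Phi^{(r-1)}$. By (3) for $r-1$ we may assume that $a$ is constant. We may also assume that $b-s\epsilon_{r-1}$ strictly increases. Then $1=m(1-a)+\psi$ contradicts Neumann's lemma.

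\emph{Step 3.} Suppose $(K_X+\Delta')\cdot C>0$ along a subsequence. This element of $\V_{r-1}$ is smaller than $s_n\epsilon_{r-1}\Sigma\cdot C$. So it equals $s\epsilon_{r-1}\Sigma\cdot C$ for some real $s\in(0,s_n)$. On a general fibre, $\Delta'(s)$ gives a numerically trivial lc pair with a coefficient $b-s\epsilon_{r-1}$. Since $s\to0$, this contradicts (3) for $r-1$. Thus (1) holds.

\emph{Step 4.} We prove (2), with $\eta$ given by (1) for $\Phi\cup\{1\}$. Replace by $1$ each coefficient $b$ of $\Theta$ with $b[x]>1$. The result $\widetilde\Theta\ge\Theta$ satisfies $\widetilde\Theta[x]=\min(1,\Theta[x])$. If $K_W+\widetilde\Theta[x]$ is not pseudo-effective, an MMP ends with a Mori fibre space \cite{BCHM10}. By (1), the pushforward of $K_W+\widetilde\Theta$ is negative on its fibres. This is impossible, as it is pseudo-effective.

\emph{Step 5.} We prove (3). By induction we may assume that $\Phi^{(r-1)}$ is finite. Then $\Phi$ is tame and $\Phi[x]$ is DCC. Apply (2) to a log smooth model $(W,\Theta)$ of $(X,\Delta)$. Since $K_X+\Delta[x]\equiv0$, pushing forward shows that no coefficient of $\Delta[x]$ exceeds $1$. So
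$$K_W+\Theta[x]\equiv\sum_{E\text{ exceptional}}a(E,X,\Delta[x])E$$
is pseudo-effective. A pseudo-effective exceptional divisor is effective, so $(X,\Delta[x])$ is lc. For fixed $x$ its coefficients lie in a finite set by the case $r=0$. Hence so do those of $\Delta$.
\end{proof}

\begin{lem}\label{l-ivol}
For pseudo-effective projective lc pairs of dimension $\le d$ with coefficients in a DCC set of real numbers, the Iitaka volume is bounded away from zero.
\end{lem}
\begin{proof}
Let $(W,C)$ be a log smooth model of a good minimal model, and let $C^v$ be the part of $C$ which is vertical over the ample model. The horizontal coefficients lie in a finite set by \cite[Theorem 1.5]{HMX14}. The divisor $K_W+C-sC^v$ is pseudo-effective for small $s>0$. Proposition \ref{p-finite}(2), applied to $C-\epsilon_1C^v$, gives a fixed $s>0$ such that $K_W+C-2sC^v$ is pseudo-effective. Choose $C'$ with $C-sC^v\le C'\le C$ and with coefficients in a fixed finite set $\{c_1,\dots,c_p\}$.

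Let $C'(y)$ be obtained by replacing $c=(c_i)$ with $y$. The $y\in[0,1]^p$ with $K_W+C'(y)$ pseudo-effective form a rational polytope. So they include a neighbourhood of $c$ in the smallest rational affine subspace containing $c$. This neighbourhood can be chosen independently of $W$: apply Proposition \ref{p-finite}(2) to $C'(c\pm\epsilon_1w)$, for $w$ in a basis of directions of the subspace. Fix a rational $q$ such that $2q-c$ and $2c-q$ lie in the neighbourhood. Then
$$\tfrac14(K_W+C)\preceq K_W+C'(q)\preceq2(K_W+C),$$
and we conclude by \ref{ss-vol}.
\end{proof}

\begin{lem}\label{l-level}
Let $\Phi\subset[0,1]$ be a DCC set with $\Phi=\Phi_{\le\gamma}$ and $\Phi_{<\gamma}$ finite. Choose $\V_r$ with $\Phi_{<\gamma}\subset\V_{r-1}$ and $\epsilon_r=t^\gamma$ (if $\gamma=0$, take $r=0$). Fix $x\in U_\eta$ with $\eta$ sufficiently small. Consider projective lc pairs of dimension $\le d$ with coefficients in $\Phi$ and $K_X+\Delta$ nef.
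\begin{enumerate}
\item For those with $K_X+\Delta\equiv t^\gamma L_\gamma$, the number $\Ivol(L_\gamma)$ is bounded away from zero.
\item The stable ones with $\vol(K_X+\Delta[x])\le c$ are log birationally bounded, for each $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\pi\colon(W,\Theta)\to X$ be a log smooth model and put $C(x)=\min(1,\Theta[x])$. This is concave in $x$. For our fixed $x$ it has the same support as $\Theta$, and its coefficients lie in a DCC set. Pick $y$, depending on the pair, such that $\Delta[y]$ is an approximation in a frame with lc and nef vertices. For small $\mu>0$ we have $x=\mu y+(1-\mu)x'$ with $x'\in U_\eta$. By concavity and Proposition \ref{p-finite}(2),
$$\mu\pi^*(K_X+\Delta[y])\preceq K_W+C(x)\preceq\pi^*(K_X+\Delta[x])+E$$
for some exceptional $E\ge0$. In case (1), $K_X+\Delta[y]\equiv y_rL_\gamma$ and $K_X+\Delta[x]\equiv x_rL_\gamma$. So $\Ivol(K_W+C(x))\le\Ivol(x_rL_\gamma)$, and Lemma \ref{l-ivol} applies. In case (2) we get $0<\vol(K_W+C(x))\le c$, and \ref{ss-vol} applies.
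\end{proof}

\subsection{Arbitrarily many scales}

\begin{proof}[Proof of Theorem \ref{t-acc}]
Suppose there is a sequence in which the coefficient of some component $D$ strictly increases. On a $\Q$-factorial dlt model, run an MMP on $K_X+\Delta_q-\delta D$ for small $\delta>0$. It ends with a Mori fibre space on which $D$ is horizontal, and the vertices remain lc and numerically trivial. Passing to a general fibre, we may assume that $\Delta=\sum b_iD_i$, where the $D_i$ are reduced, ample, numerically proportional and without common components.

Since $\Lambda$ is countable, a diagonal argument lets us assume the following for each $\gamma\ge0$: either the coefficients of all the $\Delta_{\le\gamma}$ lie in one finite set, or this fails for every subsequence. The $\gamma$ of the first kind form an initial segment $J$ of $\Lambda^{\ge0}$ containing $0$.

By the ACC for orders, there is $o\in J$ such that $\ord b_i\in J$ implies $\ord b_i\le o$. By Proposition \ref{p-finite}(3), for a fixed $x$ the pairs $(X,\Delta_{\le o}[x])$ are lc and numerically trivial, with coefficients bounded away from zero. Their complexity is non-negative \cite[Corollary 1.3]{BMSZ18}, which here means that the coefficients of the $D_i$ sum to at most $d+1$. So the number of $i$ with $\ord b_i\in J$ is bounded. We may assume these are $i=1,\dots,N$, and that each such $b_i$ is non-decreasing.

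For $\gamma\in J$ the truncation $(b_i)_{\le\gamma}$ is eventually constant. Let $c_i$ be the series with exponents in $J$ having these truncations, and write $(c_1,\dots,c_N)=\sum w_\gamma t^\gamma$. Finitely many of the $w_\gamma\in\R^N$ with $\gamma>0$ span the same space as all of them. Hence $K_X+\sum_{i\le N}c_iD_i\equiv0$ for large $n$.

So $R=\Delta-\sum_{i\le N}c_iD_i$ is numerically trivial. Its coefficients lie in a DCC set, and its order eventually exceeds any given element of $J$. It is eventually non-zero, by the choice of $D$. Its leading part is numerically trivial and so has coefficients of both signs. By Lemma \ref{l-sign} we may assume that its order is a constant $\rho$, and then $\rho\notin J$. But the coefficients of the $\Delta_{<\rho}$ lie in a finite set. So Proposition \ref{p-finite}(3) applies to $\Delta_{\le\rho}$ and gives $\rho\in J$, a contradiction.
\end{proof}

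By Theorem \ref{t-acc}, the finiteness of $\Phi_{<\gamma}$ in Lemma \ref{l-level} can always be arranged for pairs with $K_X+\Delta\equiv t^\gamma L_\gamma$.

\begin{lem}\label{l-order}
Consider projective lc pairs of dimension $\le d$, with coefficients in a DCC set, such that $K_X+\Delta$ is nef and not numerically trivial. The least $\gamma$ with $L_\gamma\not\equiv0$ lies in an ACC set.
\end{lem}
\begin{proof}
Suppose these exponents $\gamma_n$ strictly increase. Discard all terms whose exponent exceeds every $\gamma_n$. The orders of the coefficients are now bounded by some $\gamma_{n_0}$, and we take $n>n_0$.

Let $\Sigma$ be the sum of the components of $\Delta$ which are vertical over the ample model. Then $\Sigma\ne0$ for large $n$. Otherwise, along a subsequence, all coefficients would lie in a finite set, by Theorem \ref{t-acc} on the general fibres. For large $n$, the divisor $L_{\gamma_n}$ would then be a real combination of the $L_\gamma$ with $0<\gamma<\gamma_n$, and so numerically trivial.

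On a log smooth model $(W,\Theta)$, denote the transform of $\Sigma$ by the same letter. Let $\theta\in\F$ be maximal such that $\Theta-\theta\Sigma\ge0$ and $K_W+\Theta-\theta\Sigma$ is pseudo-effective. The condition is polyhedral, so $\theta$ exists and lies in the $\Q$-span of $1$ and the coefficients. It is positive because $\Sigma$ is vertical. Taking degrees on $X$ shows that $\ord\theta\ge\gamma_n$. Since $\ord\theta$ is at most some $\gamma_{n'}$, we may assume that $\theta$ strictly decreases.

The coefficients of $\Theta-\theta\Sigma$ along $\Sigma$ are positive. On a log minimal model of $(W,\Theta-\theta\Sigma)$, some component of $\Sigma$ survives and is horizontal over the ample model, since otherwise $\theta$ could be increased. So the general fibres are numerically trivial lc pairs with coefficients in a DCC set, and with a coefficient $b-\theta$ which strictly increases along a subsequence. This contradicts Theorem \ref{t-acc}.
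\end{proof}

\section{\bf Birationally bounded pairs}\label{s-bir}

Here we treat lc stable pairs that are already known to be log birationally bounded.

\subsection{Weight systems}
Let $(\mathcal W,\mathcal E)\to T$ be a projective log smooth family over a smooth variety, with $\mathcal E$ reduced. Assume that every non-empty intersection of components of $\mathcal E$ has irreducible fibres. Every bounded set of log smooth couples lies in finitely many such families, after blowing up strata. If $\mathcal E$ has $c$ components, the toroidal divisors over a fibre $(W_x,E_x)$ correspond to certain primitive vectors $v\in(\Z^{\ge0})^c$, independently of $x$.

A \emph{weight system} $S$ is a finite set of pairs $(v,b)$, with the $v$ toroidal and distinct and $b\in[0,1]\subset\F$. Blow up strata to get $\mathcal W'\to\mathcal W$ on which all these $v$ are divisors. Let $\Theta_S$ have coefficient $b$ along $v$, and coefficient $1$ along the other toroidal divisors of $\mathcal W'$. The volumes on the fibres $W'_x$ are independent of $x$ for every approximation \cite[Theorem 1.8]{HMX13}. Call $S$ \emph{big} if $K_{W'_x}+\Theta_S$ is big, and then let $Y_x(S)$ be the lc model. It does not depend on $\mathcal W'$, and its volume does not depend on $x$.

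Order the pairs $(v,b)$ coordinatewise. Write $S\le S'$ if every element of $S'$ is $\ge$ some element of $S$.

An lc stable pair $(X,\Delta)$ \emph{lies over} $x$ if we are given a birational map $W_x\bir X$ such that $E_x$ contains its exceptional divisors and the transform of $\Supp\Delta$. In that case let $S(X,\Delta)$ consist of the toroidal divisors which are divisors on $X$, with their coefficients in $\Delta$.

\begin{lem}\label{l-weights}
\begin{enumerate}
\item If $S$ is big, the $Y_x(S)$ form a uniform set, for a frame in which a fixed multiple of each $K+\Delta^j$ is base point free.
\item If $S$ is big and $S\le S'$, then $S'$ is big and $Y_x(S)\le Y_x(S')$.
\item If $(X,\Delta)$ lies over $x$, then $(X,\Delta)=Y_x(S(X,\Delta))$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \ref{ss-mmp}, $(\mathcal W',\Theta_S)$ has an lc model over $T$ whose vertices are lc and semi-ample over $T$. Its general fibres are the $Y_x(S)$. Now use Noetherian induction.

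Let $(X,\Delta)$ be either $Y_x(S)$ or a pair lying over $x$. Take a rational approximation with $m(K_X+\Delta_q)$ very ample. Its sections form a subspace of $H^0(m(K_{W_x}+E_x))$. If $\mathfrak b$ is the base ideal of this subspace, then
\begin{equation}\label{e-base}
a(D,X,\Delta_q)=a(D,W_x,E_x)+\tfrac1m\ord_D\mathfrak b
\end{equation}
for every divisor $D$ over $X$. Monomial valuations increase with their weights. So $v\le v'$ implies $a(v,X,\Delta)\le a(v',X,\Delta)$.

(2) Let $(X,\Delta)=Y_x(S)$. Given $(v',b')\in S'$, choose $(v,b)\le(v',b')$ in $S$. Then
$$a(v',X,\Delta)\ge a(v,X,\Delta)\ge1-b\ge1-b'.$$
So on a model $W'_x$ serving both systems, $a(D,X,\Delta)\ge a(D,W'_x,\Theta_{S'})$ for every prime divisor $D\subset W'_x$. By the negativity lemma, the pullback of $K_X+\Delta$ is at most that of $K_{W'_x}+\Theta_{S'}$. Being nef, it is at most the positive part of the latter.

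(3) Let $D$ be a non-toroidal prime divisor on $X$. Then $a(D,W_x,E_x)\ge1$, so $\ord_D\mathfrak b=0$ by \eqref{e-base}. Thus $W_x\bir X$ is a morphism at the generic point of the centre of $D$, and $D$ is a divisor on $W_x$. It follows that, for $S=S(X,\Delta)$, the map $W'_x\bir X$ is a birational contraction, and $\Theta_S$ is the transform of $\Delta$ plus the reduced exceptional divisor. By the negativity lemma, $(X,\Delta)$ is its lc model.
\end{proof}

\begin{prop}\label{p-bir}
Let $(X_n,\Delta_n)$ be lc stable pairs lying over points $x_n\in T$, with coefficients in a DCC set. After passing to a subsequence, $S=S(X_1,\Delta_1)$ satisfies $Y_{x_n}(S)\le(X_n,\Delta_n)$ for all $n$. If the volumes are non-increasing, then $(X_n,\Delta_n)=Y_{x_n}(S)$, so the subsequence is uniform and has constant volume.
\end{prop}
\begin{proof}
Put $S_n=S(X_n,\Delta_n)$. By Ramsey's theorem we may assume that $S_i\le S_j$ holds for all $i<j$, or for none. In the second case choose $z_{ij}\in S_j$ which is not $\ge$ any element of $S_i$. For $i<j<l$, some coordinate of $z_{jl}$ is smaller than that of $z_{ij}$. By Ramsey's theorem for triples we may assume it is always the same coordinate. This coordinate strictly decreases along $z_{12},z_{23},\dots$, contradicting the DCC.

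So $S_1\le S_n$ for all $n$. The pair $Y_{x_n}(S_1)$ has the volume of $(X_1,\Delta_1)$, and we conclude by Lemmas \ref{l-weights} and \ref{l-strict}.
\end{proof}

\section{\bf Moduli of stable pairs}\label{s-moduli}

We deduce the moduli theorem from boundedness now, because it enters our induction on dimension.

\begin{prop}\label{p-moduli}
Theorem \ref{t-bnd} in dimension $d$ implies Theorem \ref{t-moduli} in dimension $d$.
\end{prop}
\begin{proof}
\emph{Step 1.} The coefficients of the geometric fibres are sums of the $b_i$, so these fibres form a uniform set. Fix a frame for it whose span contains the $b_i$. Choose an approximation $q$ with $\Q$-independent coordinates, and let $b_q$ be the corresponding real vector. It satisfies the same rational affine relations as $b$, and the volume of $K_X+\Delta_q$ takes finitely many values.

Let $\mathcal K$ be the union of Koll\'ar's stacks for $b_q$, $d$ and these volumes. It is a proper Deligne--Mumford stack with projective coarse space \cite[Chapter 8]{K23}. The stack $\mathcal M=\mathcal M(b,d,\sigma)$ consists of the families in $\mathcal K$ whose geometric fibres are stable $\F$-pairs of volume $\sigma$. We show that it is a union of connected components. Points of one component are joined by chains of smooth curves, after extending the ground field. So consider a family $X\to C$ in $\mathcal K$ over a smooth connected curve, with one fibre in $\mathcal M$. We must show that the fibre over any $0\in C$ is in $\mathcal M$.

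\emph{Step 2.} Since the $q_j$ are independent, each $K_{X/C}+\Delta^j$ is $\Q$-Cartier. Being slc is an open condition, nefness passes to the generic fibre, and intersection numbers are constant. So the generic fibre is a stable $\F$-pair of volume $\sigma$.

Make a finite base change and shrink $C$ around $0$. Then the normalisation of $X$ has a semi-stable log resolution $W$. Let $\Theta$ be the sum of the transforms of $\Delta$ and the conductor, and of the horizontal exceptional divisors. By \ref{ss-mmp}, in a finer frame all approximations $(W,\Theta_p)$ have the same lc model $\overline X$ over $C$.

For rational $p$, the construction of stable limits \cite[Section 2.4]{K23} shows that $\overline X$ is the normalisation of a stable family $(X',\Delta'_p)\to C$ extending the generic fibre. The scheme $X'$ is determined by $\overline X$, the conductor and the gluing involution \cite[Proposition 5.3]{K13}. The last two are determined on the generic fibre, so $X'$ is independent of $p$.

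By convexity, all approximations of $(X'_0,\Delta'_0)$ in the finer frame are stable. So this fibre belongs to $\mathcal M$. By uniformity it is also stable for the approximation $q$ of Step 1. Since $\mathcal K$ is separated, $X'=X$ near $0$.
\end{proof}

\section{\bf Adjunction for Calabi--Yau fibrations}\label{s-adj}

In this section we put stable structures on the varieties $Z_{<\gamma}$. We use \cite[Theorem 1.5]{BFMT25}: the moduli b-divisor of an lc-trivial fibration with effective rational boundary is b-semi-ample.

\begin{prop}\label{p-adj}
Assume Theorem \ref{t-bnd} in dimension $<d$. Fix $\gamma>0$ and a DCC set $\Phi=\Phi_{\le\gamma}$. Consider a sequence of lc stable pairs of dimension $\le d$ with coefficients in $\Phi$. Put $\Delta'=\Delta_{<\gamma}$ and $f\colon X\to Z=Z_{<\gamma}$. Assume that $0<\dim Z<\dim X$, and that the volume of $L_\gamma$ on the general fibres of $f$ is bounded.

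After passing to a subsequence, there are lc stable pairs $(Z,\Delta_Z)$, with coefficients in a DCC set $\Psi=\Psi_{<\gamma}$, such that
$$K_X+\Delta'\equiv f^*(K_Z+\Delta_Z).$$
Along any subsequence on which $(Z,\Delta_Z)$ is uniform, the coefficients of $\Delta'$ lie in a finite set.
\end{prop}
\begin{proof}
\emph{Step 1.} Let $K=\C(Z)$ and let $(F,\Delta_F)$ be the generic fibre. Over $\overline K\simeq\C$ these pairs are log birationally bounded, by Theorem \ref{t-acc} and Lemma \ref{l-level}(2). The bounded model is defined over $K$ by \ref{ss-vol}. So its strata are defined over an extension $K'$ of bounded degree. Proposition \ref{p-bir} gives stable pairs $(Y,\Delta_Y)\le(F,\Delta_F)$, defined over $K'$, with constant volume and finitely many coefficients.

Truncate below $\gamma$. The pullback of $K_F+\Delta'_F\equiv0$ minus that of the nef divisor $K_Y+\Delta'_Y$ is effective, hence zero. So $(Y,\Delta'_Y)$ and $(F,\Delta'_F)$ are crepant birational.

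\emph{Step 2.} By Proposition \ref{p-moduli}, the $(Y,\Delta_Y)$ are $K'$-points of a fixed proper Deligne--Mumford stack with projective coarse space. This stack has a finite cover by a projective scheme \cite[Th\'eor\`eme 16.6]{LMB00}. Using resolution and Noetherian induction, and enlarging $K'$ by bounded degree, we may assume the following. There is a fixed family $g\colon(\mathcal Y,\Delta_{\mathcal Y})\to T$ in the stack, over a smooth projective variety, such that $(Y,\Delta_Y)$ is its fibre at some $y\in T(K')$. Moreover, $K'/K$ is Galois with group $G$ of constant order. Since $Y$ is normal, so are the generic fibre of $g$ and $\mathcal Y$.

Truncate the frame of the family below $\gamma$, and express the truncations in a new frame $(\lambda_j)$ as in \ref{ss-frames}. We get $\Delta'_{\mathcal Y}=\sum\lambda_j\Delta^j$, where the $\Delta^j$ are convex combinations of the old vertices. So $(\mathcal Y,\Delta^j)\to T$ is locally stable, and $K_{\mathcal Y/T}+\Delta^j$ is nef over $T$. It is numerically trivial on $Y$, hence on all fibres. By abundance,
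$$m(K_{\mathcal Y/T}+\Delta^j)\sim g^*M_j$$
for some $m$ and line bundles $M_j$. A locally stable family over a smooth base has zero discriminant, and local stability survives base change. So $M_j/m$ determines the moduli b-divisor. By b-semi-ampleness we may assume that every $M_j$ is base point free.

\emph{Step 3.} A section $s$ of $M_j$ with $s(y)\ne0$ gives a rational $m$-canonical form $\xi_j(s)$ on $Y$, hence on $F_{K'}$. By Step 1,
\begin{equation}\label{e-div}
\sum_j\tfrac{\lambda_j}{m}\ddiv_F\xi_j(s_j)=-\Delta'_F.
\end{equation}
The $\lambda_j$ are independent, so each of these divisors is $G$-invariant. Thus $G$ preserves the $K'$-line containing the $\xi_j(s)$. Put $l=m|G|$. The norms $N_j(s)=\bigotimes_{h\in G}h\xi_j(s)$ are $l$-canonical forms on $F$, proportional over $K$. They span a finite-dimensional complex vector space $\mathcal N_j$.

For a divisorial valuation $v=c\ord_E$ and a rational $i$-canonical form $\zeta$, put $w_v(\zeta)=c(i+\ord_E\zeta)$. By the Hurwitz formula this is unchanged under finite field extensions. Fix a rational top form $\theta$ on $Z$. If $v|_K$ is non-trivial, and $\xi$ is a relative $i$-canonical form, put
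$$\nu_v(\xi)=w_v(\xi\otimes\theta^i)-w_{v|_K}(\theta^i).$$
This is independent of $\theta$, additive in tensor products, and compatible with the extension $K'/K$.

Let $u$ be a divisorial valuation of $K'$. The point $y$ extends to its valuation ring. Let $Y_u$ be the induced family and $Y_0$ its closed fibre. For $v$ over $u$,
$$\nu_v(\xi_j(s))=u(s)+m\,a(v,Y_u,\Delta^j+Y_0).$$
By local stability the minimum over such $v$ is $u(s)\ge0$, and it is attained at the components of $Y_0$. These also minimise $\nu_v$ on every other form in the same $K'$-line, in particular on the conjugates $h\xi_j(s)$. So the minimum of $\nu_v(N_j(s))$ is attained there. It is the sum of $u'(s)$ over the conjugates $u'$ of $u$, counted with multiplicity, and so it vanishes for general $s$.

We conclude that $\nu_v\ge0$ on every $\mathcal N_j$. Also, each prime divisor $P$ over $Z$ has an extension $v_P$ to $\C(X)$, independent of $j$, such that the minimum of $\nu_{v_P}$ on $\mathcal N_j$ is zero.

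\emph{Step 4.} Choose non-zero $\xi_j\in\mathcal N_j$. By \eqref{e-div}, the divisor
$$\Delta'+\sum_j\tfrac{\lambda_j}l\ddiv_X(\xi_j\otimes\theta^l)$$
is vertical. In a sufficiently fine frame its vertices are vertical and $\Q$-linearly trivial over $Z$. So it equals $f^*D$, and $D$ is ample. Put $\Delta_Z=D-\ddiv\theta$. The definitions give
\begin{equation}\label{e-adj}
a(v,X,\Delta')=a(v|_K,Z,\Delta_Z)+\sum_j\tfrac{\lambda_j}l\nu_v(\xi_j).
\end{equation}

Take a resolution $Z'\to Z$ on which the ratios of elements of each $\mathcal N_j$ define a free linear system. Let $G_j$ be the member given by $\xi_j$. By Step 3, $\ord_PG_j=\nu_{v_P}(\xi_j)$. Taking $v=v_P$ in \eqref{e-adj} shows that the crepant boundary on $Z'$ is $B+\sum\frac{\lambda_j}lG_j$, where $(Z',B)$ is sub-lc and independent of the $\xi_j$. For general $\xi_j$, Bertini's theorem shows that $(Z,\Delta_Z)$ is sub-lc.

Let $E$ be a vertical prime divisor on $X$, with coefficient $b$ in $\Delta'$, and write $\ord_E|_K=m_E\ord_P$. By \eqref{e-adj},
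\begin{equation}\label{e-coeff}
1-b=m_E\,a(P,Z,\Delta_Z)+\psi,\qquad\psi\in\tfrac1l\textstyle\sum\Z^{\ge0}\lambda_j.
\end{equation}
Every prime divisor $P\subset Z$ arises in this way, and its coefficient is $1-(1-b-\psi)/m_E$. So $\Delta_Z$ is effective, and its coefficients lie in a DCC set by \ref{ss-dcc}.

If $(Z,\Delta_Z)$ is uniform, the right side of \eqref{e-coeff} lies in a DCC set by \ref{ss-uniform}. The left side lies in an ACC set, so $b$ takes finitely many values. The horizontal coefficients are covered by Theorem \ref{t-acc}.
\end{proof}

\section{\bf Boundedness of stable pairs}

We now prove Theorem \ref{t-bnd}. The induction requires a finer comparison than that of volumes.

\subsection{Intersection numbers}\label{ss-numbers}
Let $(X,\Delta)$ be an lc stable pair of dimension $d$. An \emph{index} is a sequence $\alpha=(\alpha_1\le\dots\le\alpha_d)$ in $\Lambda^{\ge0}$. Order indices coordinatewise, and put $L^\alpha=L_{\alpha_1}\cdots L_{\alpha_d}$.

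Let $\omega_i$ be the least $\gamma$ with $\dim Z_\gamma\ge i$. Let $\kappa_1<\dots<\kappa_h$ be the distinct entries of the index $\omega$, and put $\kappa_{h+1}=\infty$ and $V_i=Z_{<\kappa_{i+1}}$. Thus $V_0$ is a point and $V_h=X$. Let $u_i>0$ be the volume of $L_{\kappa_i}$ on the general fibres of $Z_{\kappa_i}\to V_{i-1}$. Then $L^\alpha=0$ unless $\alpha\ge\omega$, and
\begin{equation}\label{e-product}
L^\omega=\prod_iu_i,\qquad L^{(\beta,\omega_{>\gamma})}=L^\beta(Z_\gamma)\prod_{\kappa_i>\gamma}u_i.
\end{equation}
Here $\beta$ has $\dim Z_\gamma$ entries, all at most $\gamma$, and $\omega_{>\gamma}$ lists the entries of $\omega$ above $\gamma$.

Given a second pair $(X',\Delta')$, call $\alpha$ \emph{decisive} if it is minimal among the indices with $L^\alpha\ne L'^\alpha$. Write $X\lhd X'$ if some intersection numbers differ and $L^\alpha<L'^\alpha$ for every decisive $\alpha$. This implies that $X'$ has the larger volume. Indeed, the volume is a sum of positive multiples of $L^\alpha t^{\alpha_1+\dots+\alpha_d}$, and the differing indices with the least sum are decisive.

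\begin{prop}\label{p-main}
Every sequence of lc stable pairs of dimension $d$ with coefficients in a DCC set has a subsequence which is either uniform with all $L^\alpha$ constant, or satisfies $X_n\lhd X_{n'}$ for all $n<n'$.
\end{prop}

We prove this together with Theorem \ref{t-bnd}, by induction on $d$. Both are trivial for $d=0$. Assume both in dimension $<d$.

\begin{proof}[Proof of Proposition \ref{p-main}]
\emph{Step 1.} We first treat the leading index. Lemma \ref{l-order}, applied to the general fibres of $X\to Z_{<\omega_i}$, lets us assume that each $\omega_i$ is constant or strictly decreasing. If one of them decreases, then for any two members the index $\omega$ of the later one is the only decisive index, and we are done. So assume that $\omega$ is constant. We are likewise done if $L^\omega$ strictly increases, so assume it is non-increasing.

Theorem \ref{t-acc} and Lemma \ref{l-level}(1), applied to $\Delta_{\le\kappa_i}$ on the general fibres of $X\to V_{i-1}$, bound each $u_i$ away from zero. By \eqref{e-product} they are then bounded above.

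We make each $Z_\gamma$ into a stable pair, by descending induction on $i$. Suppose $V_i$ has been given a boundary. For $\kappa_i\le\gamma<\kappa_{i+1}$, the morphism $V_i\to Z_\gamma$ is birational, and we push forward the truncated boundary. If $i\ge2$, Proposition \ref{p-adj} applied to $Z_{\kappa_i}\to V_{i-1}$ gives a boundary on $V_{i-1}$. The coefficients on the $V_i$ lie in a DCC set $\Psi$, and the log canonical class of $Z_\gamma$ pulls back to that of $(X,\Delta_{\le\gamma})$.

The general fibres of $Z_{\kappa_i}\to V_{i-1}$ are log birationally bounded by Lemma \ref{l-level}(2). By Proposition \ref{p-bir} we may assume that every $u_i$ is non-decreasing. Hence all $u_i$ are constant. By the same proposition we may assume that $Z_{\kappa_1}$ is uniform.

\emph{Step 2.} We isolate the bounded part of the tower. By a diagonal argument we may assume, for each $\gamma$, that the sequence $Z_\gamma$ is uniform or has no uniform subsequence. Let $I$ be the largest initial segment of $\Lambda^{\ge0}$ on which it is uniform. It contains $\kappa_1$.

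Let $\kappa$ be the first $\kappa_i$ outside $I$, possibly $\infty$, and put $V=Z_{<\kappa}$. By the ACC for orders, some $\gamma_0\in I$ bounds all the $\kappa_i\in I$ and all the orders of elements of $\Psi$ that lie in $I$. Take bounded log resolutions of the pairs $Z_{\gamma_0}$, appearing as fibres over points $x_n$ of a family as in Section \ref{s-bir}. For $\gamma_0\le\gamma\in I$, the morphism $Z_\gamma\to Z_{\gamma_0}$ is birational, and no coefficient on $Z_\gamma$ has order above $\gamma_0$. So $Z_\gamma$ lies over $x_n$.

For each such $\gamma$, Proposition \ref{p-bir} shows that, along a subsequence, all $Z_\gamma$ come from one weight system. So $S(Z_\gamma)$ takes finitely many values there. By another diagonal argument we may assume that $S(Z_\gamma)$ equals a fixed $S^\gamma$ for $n\ge n(\gamma)$.

A divisor $v$ occurring in $S^\gamma$ occurs in all later systems, with compatible coefficients. These are the truncations of a series $b_v$ with exponents in $I$. The $b_v$ satisfy the DCC. Indeed, in a strictly decreasing sequence we could replace each term by an element of $\Psi$ agreeing with it far enough to separate it from its neighbours.

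By Dickson's lemma, the pairs $(v,b_v)$ have a finite set $S$ of minimal elements, and each of them is $\ge$ an element of $S$. For all large $\gamma\in I$ we have $S_{\le\gamma}\subset S^\gamma$, and so $S^\gamma\le S_{\le\gamma}\le S^\gamma$. By Lemma \ref{l-weights}(2), $Y_x(S_{\le\gamma})=Y_x(S^\gamma)$.

The system $S$ is big. To see this, note that the finitely many inequalities defining pseudo-effectivity can be tested on a single truncation. So $K_{W'_x}+\Theta_S$ has an ample model, which dominates those of its truncations.

Put $(Z,\Delta^\infty)=Y_{x_n}(S)$. By Lemma \ref{l-weights}(1),
$$K_Z+\Delta^\infty=\sum_s\lambda_sH_s,$$
where the frame is fixed and has exponents in $I$, and the $mH_s$ are free for a fixed $m$. We may assume that the intersection numbers of the $H_s$ are constant. Choose a large $\gamma_1\in I$ bounding the orders of the $\lambda_s$. For $\gamma_1\le\gamma\in I$ and $n\ge n(\gamma)$, the pair $Z_\gamma$ is $(Z,\Delta^\infty_{\le\gamma})$. Discarding finitely many terms, we get birational morphisms $\pi\colon V\to Z$. Put
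$$R=K_V+\Delta_V-\pi^*(K_Z+\Delta^\infty).$$
Its coefficients lie in a DCC set by \ref{ss-uniform}. Let $\rho_n$ be the order of $R$, or $\kappa$ if $R=0$. Then $\rho_n>\gamma_1$, and $\rho_n$ eventually exceeds any given element of $I$. Writing $\lambda_s=\sum\lambda_{s,\gamma}t^\gamma$, we have on $X$
\begin{equation}\label{e-low}
L_\gamma\equiv\sum_s\lambda_{s,\gamma}H_s\qquad\text{for }\gamma<\rho_n.
\end{equation}
We may assume that $\rho_n$ is constant or strictly monotone. If $\rho_n=\infty$ for all $n$, then $(X,\Delta)=(Z,\Delta^\infty)$ and we are done. So assume that $\rho_n$ is finite.

\emph{Step 3.} We cut by the $H_s$. For $\mathbf s=(s_1,\dots,s_a)$ with $1\le a\le d$, put $H_{\mathbf s}=H_{s_1}\cdots H_{s_a}$. Intersect the pullbacks to $X$ of general members of the $|mH_{s_i}|$. The number of components is bounded, as it can be counted on $Z$, so we may assume it is constant. Monodromy permutes the components transitively, so they have the same intersection numbers. If there are any, let $Q_{\mathbf s}$ be one of them. With the restriction of $\Delta$ it is an lc stable pair, whose divisors $L_\gamma$ are the restrictions of
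$$L_0+m\textstyle\sum H_{s_i}\quad\text{and}\quad L_\gamma\ \ (\gamma>0).$$
By induction we may assume that each sequence $Q_{\mathbf s}$ satisfies the conclusion of the proposition.

Take two members $X$ and $X'$, with $X'$ the later one. Let $\rho$ be the smaller of their exponents $\rho_n$. Fix $\delta<\rho$, and let $J=\{s\mid\ord\lambda_s\le\delta\}$.

\emph{Claim.} Let $\beta=(\delta,\dots,\delta,\bar\beta)$, where $\delta$ occurs $a\ge1$ times and the entries of $\bar\beta$ exceed $\delta$. Suppose that $X$ and $X'$ have the same intersection numbers at all indices $<\beta$. Then the differences
$$H'_{\mathbf s}\cdot L'^{\bar\beta}-H_{\mathbf s}\cdot L^{\bar\beta},\qquad\mathbf s\in J^a,$$
are non-negative, and $L'^\beta-L^\beta$ is a combination of them with positive coefficients.

For the second assertion, let $\gamma$ run over $\delta$ and the orders of the $\lambda_s$, $s\in J$. Choose positive reals $x_\gamma$ decreasing sufficiently fast. By \eqref{e-low},
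$$N=\sum x_\gamma L_\gamma\equiv\sum_{s\in J}c_sH_s\qquad\text{with all }c_s>0,$$
and the same holds on $X'$. Now expand $N^a\cdot L^{\bar\beta}$ in both ways. The first expansion is $x_\delta^aL^\beta$ plus terms with indices $<\beta$.

We prove the first assertion by induction on $\beta$. This is legitimate because only entries in the well-ordered set of exponents of $\Delta$ and $\Delta'$ matter. For smaller indices of the same shape, all the differences vanish, by induction and the second assertion. Consider an index $<\bar\beta$ on $Q_{\mathbf s}$, and use \eqref{e-low} to replace its factors $L_\gamma$ with $\gamma\le\delta$. This expresses its intersection number as a fixed combination of numbers belonging to smaller indices of the same shape as $\beta$. So $Q_{\mathbf s}$ and $Q'_{\mathbf s}$ agree at all indices $<\bar\beta$. Either they also agree at $\bar\beta$, or $\bar\beta$ is decisive for them. In both cases the difference is non-negative, and the claim follows.

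So $L^\alpha<L'^\alpha$ for every decisive $\alpha$ with $\alpha_1<\rho$. Any other decisive index is $\ge(\rho,\dots,\rho,\omega_{>\rho})$, where $\rho$ occurs $e=\dim Z_\rho$ times. By \eqref{e-product}, $X\lhd X'$ will follow from:
\begin{itemize}
\item[$(*)$] the pairs $Z_\rho$ and $Z'_\rho$ do not have the same intersection numbers, and if they differ only in $L_\rho^e$, then this number is larger on $Z'_\rho$.
\end{itemize}

\emph{Step 4.} Suppose that $\rho_n$ is strictly monotone. We may assume that $\rho_n<\kappa$, and that the signs in Lemma \ref{l-sign} hold for all $n$.

If $\rho_n$ increases, then $Z'_\rho=(Z',\Delta'^{\infty}_{\le\rho})$. On $V$, the pullback of the log canonical divisor of $Z_\rho$ is $\pi^*(K_Z+\Delta^\infty_{\le\rho})+t^\rho R_\rho$, with $0\ne R_\rho\le0$. The volume of $(Z,\Delta^\infty_{\le\rho})$ is the same for all members. So Lemma \ref{l-strict} shows that $Z_\rho$ has smaller volume than $Z'_\rho$.

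If $\rho_n$ decreases, then $Z_\rho=(Z,\Delta^\infty_{\le\rho})$ and $0\ne R'_\rho\ge0$, with the same conclusion. In both cases $(*)$ follows.

\emph{Step 5.} Suppose that $\rho_n=\rho$ is constant. Then $\rho\notin I$, and the pair $Z_{<\rho}$ is $(Z,\Delta^\infty)$. All $Z_\gamma$ with $\gamma<\rho$ are uniform, so $Z_\rho$ has no uniform subsequence. By Ramsey's theorem, either $(*)$ holds for any two members of some subsequence, or we may assume that $L_\rho^e$ is non-increasing and all other intersection numbers of $Z_\rho$ are constant. We rule out the latter.

Write $(Y,\Delta_Y)$ for the pair $Z_\rho$. By the claim with $\delta=\gamma_1$ and by \eqref{e-product}, all numbers $H_{\mathbf s}\cdot L_\rho^{e-a}$ on $Y$ with $a\ge1$ are constant.

The coefficients of $\Delta_{Y,<\rho}$ lie in a finite set. If $\rho=\kappa$, this is the last assertion of Proposition \ref{p-adj}. If $\rho<\kappa$, then $(Y,\Delta_{Y,<\rho})\to(Z,\Delta^\infty)$ is crepant birational, so the coefficients satisfy both the DCC and the ACC. Thus Lemma \ref{l-level} applies to $(Y,\Delta_Y)$.

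Put $H=m\sum H_s$, which is ample and free on $Z$. Let $Q$ be a component of the pullback to $Y$ of a general member of $|H|$. With the restriction of $\Delta_Y$, the $Q$ are stable pairs of dimension $<d$ and constant volume. So they are uniform by induction. Fix $x$ as in Lemma \ref{l-level}, with $\eta$ so small that their frame stays positive at $x$. Then $(Q,\Delta_Y[x]|_Q)$ is lc. As $Q$ is general with respect to a log resolution of $(Y,\Supp\Delta_Y)$, the non-lc locus of $(Y,\Delta_Y[x])$ lies in finitely many fibres of $Y\to Z$.

Extending $b\mapsto b[x]$ to an $\R$-linear functional on $\F$, we get
$$K_Y+\Delta_Y[x]\equiv x_rL_\rho+\sum c'_sH_s$$
with constant $c'_s$. This divisor is ample over $Z$. So it is positive on the non-lc locus, and its negative extremal rays are not contracted over $Z$. By the cone theorem for arbitrary pairs \cite[Theorem 1.1]{F11}, these rays are spanned by curves of degree $\ge-2d$. Hence $K_Y+\Delta_Y[x]+2dH$ is nef, and
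$$\vol(K_Y+\Delta_Y[x])\le(K_Y+\Delta_Y[x]+2dH)^e=x_r^eL_\rho^e+\text{a constant}.$$
The right side is bounded above. By Lemma \ref{l-level}(2), the $(Y,\Delta_Y)$ are log birationally bounded. Their volumes are non-increasing, so Proposition \ref{p-bir} gives a uniform subsequence. This is a contradiction.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t-bnd}]
By Proposition \ref{p-main} and \ref{ss-numbers}, a sequence of lc stable pairs with non-increasing volumes has a uniform subsequence of constant volume. With \ref{ss-uniform}, this proves the theorem for lc pairs.

The normalisation of a stable pair $(X,\Delta)$, with the conductor added, is a disjoint union of lc stable pairs with coefficients in $\Phi\cup\{1\}$. Their volumes are positive and add up to the volume of $(X,\Delta)$. So (1) follows from Neumann's lemma.

If the total volume is $\sigma$, the same lemma bounds the number of components and leaves finitely many values for their volumes. So the components form a uniform set. Use its frame to write $\Delta=\sum\lambda_j\Delta^j$. Each $K_X+\Delta^j$ is $\Q$-Cartier because the $\lambda_j$ are independent. On the normalisation, the conductor has coefficient $1$ in every vertex. Hence $(X,\Delta^j)$ is slc and $K_X+\Delta^j$ is nef. The intersection numbers are sums over boundedly many components, so they lie in a finite set. This proves (2) and completes the induction.
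\end{proof}

\begin{proof}[Proof of Theorem \ref{t-moduli}]
Combine Theorem \ref{t-bnd} with Proposition \ref{p-moduli}.
\end{proof}

\section{\bf An example}\label{s-example}

The volume in Theorem \ref{t-bnd} has to be fixed, even for Calabi--Yau surfaces with integral $B$ and $A$.

Let $C\subset\PP^2$ be a smooth cubic and $L$ a line transverse to it. At a point of $C\cap L$ take local coordinates with $L=\{x=0\}$ and $C=\{y=0\}$. Let $\pi\colon X_n\to\PP^2$ be the blowup with weights $(1,n)$, and let $E$ be its exceptional curve, so that $E^2=-1/n$. Let $B$ and $\widetilde L$ be the transforms of $C$ and $L$. Then $(X_n,B)$ is plt and $K_{X_n}+B\sim0$. The divisor $A=2\widetilde L+E=2\pi^*L-E$ satisfies
$$A\cdot E=\tfrac1n,\qquad A\cdot\widetilde L=2-\tfrac1n,\qquad A^2=4-\tfrac1n.$$
Its support meets every curve, so it is ample. Thus $(X_n,B+tA)$ is a stable $\R(t)$-pair with coefficients in $\{1,t,2t\}$ and volume $(4-\frac1n)t^2$. These volumes increase and stay below $4t^2$. The surfaces $X_n$ have singularities of type $A_{n-1}$, so they are unbounded.

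\end{document}
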